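\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Doubling metrics and nilpotent structure in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sanders proved that, in a hereditarily monomial group, a normal set with relative polynomial growth of order $d$ lies in an $O(d\log^32d)$-dimensional ball of comparable size. We prove this in every group, with the optimal dimension $O(d)$. Normality can also be dropped if the metric is only required to be left invariant.

The same method gives quasi-polynomial bounds in the Breuillard--Green--Tao theorem on approximate groups, and extends Gromov's theorem to growth $n^{(\log n)^c}$.
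\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and let $A\subset G$ be a \emph{symmetric neighbourhood of the identity}, so that $1_G\in A=A^{-1}$. We write $A^n$ for the set of products of $n$ elements of $A$, and call $A$ \emph{normal} if it is invariant under conjugation. When $G$ is abelian, finite sets whose powers grow slowly are described by Fre{\u\i}man's theorem, in the form due to Green and Ruzsa \cite{GR}: they are dense in coset progressions of bounded dimension.

One substitute for progressions makes sense in any group. Given a left invariant pseudo-metric $\rho$, let $B(\rho,\delta)$ be the closed ball of radius $\delta$ about $1_G$. A finite ball with $\delta>0$ is called \emph{$d$-dimensional} if
\[
|B(\rho,2\delta')|\leq 2^d|B(\rho,\delta')|\quad\text{whenever }0<\delta'\leq\delta.
\]
Extending his abelian result \cite{SanA}, Sanders proved the following. A finite group is \emph{hereditarily monomial} if every irreducible representation of every subgroup is induced from a one-dimensional representation.

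\begin{theorem}[Sanders \cite{San}]\label{thm.old}
In a hereditarily monomial group, a normal symmetric neighbourhood of the identity $A$ satisfying $|A^n|\leq n^d|A|$ for every $n\geq1$ lies in an $O(d\log^32d)$-dimensional ball of a bi-invariant pseudo-metric, of size at most $\exp(O(d\log 2d))|A|$.
\end{theorem}

Our main result needs no assumption on the group, and uses the growth condition at just one scale. Here and below $C$ and $c$ are sufficiently large and sufficiently small positive absolute constants, which may change between occurrences.

\begin{theorem}\label{thm.main}
Suppose that $G$ is any group, $d\geq1$, and $A$ is a finite symmetric neighbourhood of the identity with $|A^n|\leq n^d|A|$ for some $n\geq Cd^3$. Then there is an $O(d)$-dimensional ball $B$ in a left invariant pseudo-metric with $A\subset B\subset A^n$. If $A$ is normal then the pseudo-metric may be taken to be bi-invariant.

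In particular, if the growth condition holds for all $n$ then we may take $|B|\leq\exp(O(d\log2d))|A|$.
\end{theorem}

The dimension is optimal up to the constant. Indeed, $A=\{-1,0,1\}^d\subset\Z^d$ satisfies the hypothesis for all $n$. Any finite $B\supset A$ has $|B+B+B|\geq2^d|B|$ by the inequality $|B+B+\{0,1\}^d|\geq2^d|B|$ of Green and Tao \cite{GT}, and so $|B+B|\geq2^{d/3}|B|$ by Pl\"unnecke's inequality.

For small tripling, \cite{San} treats normal subsets of finite nilpotent groups, with unspecified bounds depending on the class. We have the following.

\begin{theorem}\label{thm.trip}
Suppose that $G$ is any group, $K\geq3$, and $A$ is a finite symmetric neighbourhood of the identity with $|A^3|\leq K|A|$. Then there is an $O(\log^2K\log\log K)$-dimensional ball $B$ in a left invariant pseudo-metric with $A\subset B\subset A^{26}$. In particular $|B|\leq K^{24}|A|$.
\end{theorem}

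The closest quantitative result known to us in this generality comes from work of Sanders \cite{SanB,SanC} and Croot and Sisask \cite{CS}. It gives sets $S$ with $S^k\subset A^4$ and $|S|\geq\exp(-O(k^2\log^2K))|A|$. The balls in Theorem \ref{thm.trip} give $S^k\subset A^{26}$ with $|S|$ decaying only polynomially in $k$.

Qualitatively, sets of small tripling are understood. Building on Hrushovski \cite{Hru}, Breuillard, Green and Tao \cite{BGT} showed that they are covered by $O_K(1)$ cosets of a finite-by-nilpotent subgroup. Their proof uses ultraproducts and the solution of Hilbert's fifth problem, and gives no explicit bound on the number of cosets. Bounds are known for special classes, such as residually nilpotent groups \cite{Toi}. Doubling metrics lead to a bound in general.

\begin{theorem}\label{thm.nil}
Suppose that $G$, $K$ and $A$ are as in Theorem \ref{thm.trip}. Then there are subgroups $H\lhd\Gamma\leq G$ such that $H\subset A^8$, the quotient $\Gamma/H$ is nilpotent of class $O(\log^5K)$, and $A$ is covered by $\exp(O(\log^CK))$ left cosets of $\Gamma$.
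\end{theorem}

A polynomial bound is impossible here, as Eberhard observed \cite{Ebe}. For example, when $N$ is large the set $\{-N,\dots,N\}^d\cdot S_d\subset\Z^d\rtimes S_d$ has tripling at most $3^d$ and needs $d!$ cosets. We have not tried to optimise the exponent $C$.

Shalom and Tao \cite{ST} extended Gromov's theorem \cite{Gro} to growth $n^{c(\log\log n)^c}$. Theorem \ref{thm.nil} removes one logarithm.

\begin{corollary}\label{cor.gromov}
Suppose that $G$ is generated by a finite symmetric neighbourhood of the identity $S$, and $|S^n|\leq n^{(\log n)^c}|S|$ for some $n\geq C$. Then $G$ is virtually nilpotent.
\end{corollary}

Ideally, tripling $K$ would place $A$ in an $O(\log K)$-dimensional ball of size $K^{O(1)}|A|$. We do not prove this. Theorem \ref{thm.main} has the right dimension, under a stronger hypothesis, but keeps Sanders's size bound; Theorem \ref{thm.trip} has the right size but roughly squares the dimension. For abelian groups the ideal statement is a form of the polynomial Fre{\u\i}man--Ruzsa conjecture, where the best general result known to us is that of Raghavan \cite{Rag}, which loses a factor of $\log\log K$.

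Our pseudo-metrics come from orbits of vectors in $\ell^2(G)$, and we measure their balls by the Gaussian sums of \S\ref{sec.gauss}. In \S\ref{sec.growth} we show that if no small move of the vector improves its growth rate at one scale, then that rate persists at larger scales. In \S\ref{sec.scales} we use this to move the vector until its balls are doubling at every small scale. Normal sets are handled in \S\ref{sec.bohr}. In \S\ref{sec.flat} we show that the orbit of an extremal vector is nearly flat, and in \S\ref{sec.comm} we deduce nilpotence. The theorems are assembled in \S\ref{sec.proofs}, using an almost-periodicity lemma from the appendix.

\section{Length functions and Gaussian sums}\label{sec.gauss}

We begin by fixing notation. A \emph{length function} is a map $\rho:G\to[0,\infty)$ with $\rho(1_G)=0$, $\rho(g^{-1})=\rho(g)$ and $\rho(gh)\leq\rho(g)+\rho(h)$. We identify it with the left invariant pseudo-metric $\rho(x^{-1}y)$, which is bi-invariant exactly when $\rho$ is invariant under conjugation.

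The group acts on real $\ell^2(G)$ by $(gf)(x)=f(g^{-1}x)$. Each vector $f$ gives a length function $\rho_f(g):=\|gf-f\|$, whose balls we write $B_f(r)$. Note that $|\rho_f-\rho_{f'}|\leq2\|f-f'\|$.

A \emph{bump} is a finitely supported non-negative unit vector $f_0\in\ell^2(G)$. Whenever a bump has been fixed we put
\[
\chi(g):=\langle gf_0,f_0\rangle=1-\tfrac12\rho_{f_0}(g)^2,\qquad T:=\supp\chi=(\supp f_0)(\supp f_0)^{-1}.
\]
The set $T$ is finite and symmetric, $0\leq\chi\leq1$, and
\begin{equation}\label{eq.near}
\text{if }\|f-f_0\|\leq\tfrac14\text{ then }\chi\geq\tfrac12\text{ on }B_f(\tfrac12),\text{ so }B_f(\tfrac12)\subset T.
\end{equation}
For $t>0$ and $u,v\in\ell^2(G)$ define
\[
\Theta_t(u,v):=\sum_{g}\chi(g)\exp\left(-\frac{\|gu-v\|^2}{2t}\right),\qquad\Theta_t(u):=\Theta_t(u,u).
\]
We write $\mu_{f,t}$ for the symmetric probability measure
\[
\mu_{f,t}(g):=\Theta_t(f)^{-1}\chi(g)\exp(-\rho_f(g)^2/2t).
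\]

\begin{lemma}\label{lem.cs}
We have $\Theta_t(u,v)^2\leq\Theta_t(u)\Theta_t(v)$.
\end{lemma}
\begin{proof}
Expanding $\chi$ gives
\[
\Theta_t(u,v)=\sum_{x,y}f_0(x)f_0(y)\exp(-\|y^{-1}u-x^{-1}v\|^2/2t).
\]
The Gaussian kernel on a Hilbert space is positive definite, so the Cauchy--Schwarz inequality applies.
\end{proof}

\section{Growth of Gaussian sums}\label{sec.growth}

In this section and the next we fix a bump $f_0$ and a real number $D\geq1$, and write
\[
\phi(f,r):=D^{-1}\log\Theta_{r^2/D}(f),\qquad\Psi(f,r):=\phi(f,r)-\log r.
\]
Thus $\Psi$ is constant in $r$ when the sum grows like $r^D$. The function $\phi$ is continuous, non-decreasing in $r$, and at most $D^{-1}\log|T|$. Our aim is the following.

\begin{proposition}\label{prop.growth}
Suppose that $\|f-f_0\|\leq1/4$, that $0<r\leq R\leq1/6$, that $\Psi(f,2r)\leq\Psi(f,r)$, and that
\[
\Psi(f',r')\leq\Psi(f,r)+\frac{\|f'-f\|}{R}+\frac{r^2}{R^2}
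\]
whenever $\|f'-f\|\leq6r$ and $r/2\leq r'\leq r$. Then $\Psi(f,R)>\Psi(f,r)-16$.
\end{proposition}

We first compare Gaussian sums with balls.

\begin{lemma}\label{lem.basic}
The following hold.
\begin{enumerate}
\item If $s\geq r+2\|f-f'\|$ then $\phi(f',s)\geq\phi(f,r)-1/2$.
\item If $\|f-f_0\|\leq1/4$ and $r\leq1/2$ then $|B_f(r)|\leq e^{D(\phi(f,r)+2)}$.
\item If $a>0$ and $\phi(f,2r)\leq\phi(f,r)+a$, then $\E\rho_f^2\leq8ar^2/3$ under $\mu_{f,r^2/D}$, and $|B_f(3\sqrt a\,r)|\geq\frac12e^{D\phi(f,r)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the Cauchy--Schwarz inequality gives $\rho_{f'}^2\leq(\rho_f+2\|f-f'\|)^2\leq s^2(\rho_f^2/r^2+1)$. For (2), each element of $B_f(r)$ contributes at least $\frac12e^{-D/2}$ to $\Theta_{r^2/D}(f)$, by \eqref{eq.near}.

In (3) the hypothesis says that $\E\exp(3D\rho_f^2/8r^2)\leq e^{aD}$, and Jensen's inequality gives the first claim. By Markov's inequality the ball then has measure at least $1/2$, while each point has measure at most $e^{-D\phi(f,r)}$.
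\end{proof}

The proof of the proposition rests on the product formula for Gaussians, in the spirit of the theta function identities used for lattices in \cite{RS}.

\begin{proof}[Proof of Proposition \ref{prop.growth}]
Write $t=r^2/D$, $\Theta=\Theta_t(f)$, $\mu=\mu_{f,t}$, $\rho=\rho_f$ and $b(g)=gf-f$. Put $k_n(w)=\exp(-\rho(w)^2/2nt)$. For $n\geq2$ and any vectors $x,y$,
\[
\|x\|^2+\frac{\|y-x\|^2}{n-1}=\frac{\|y\|^2}{n}+\frac{n}{n-1}\left\|x-\frac yn\right\|^2.
\]
Take $x=b(g)$ and $y=b(w)$, so that $\|y-x\|=\rho(g^{-1}w)$. This gives
\[
\sum_g\mu(g)k_{n-1}(g^{-1}w)=k_n(w)\,\Theta^{-1}\,\Theta_{t(n-1)/n}\big(f,f+b(w)/n\big).
\]
If $\rho(w)\leq6nr$ we may apply Lemma \ref{lem.cs}, and then the hypothesis with $r'=r\sqrt{(n-1)/n}$ to both $f$ and $f+b(w)/n$. Hence, with
\[
q_n(w):=1_{\rho(w)\leq6nr}\exp(-D\rho(w)/nR),
\]
we have for all $w$ that
\begin{equation}\label{eq.step}
q_n(w)\sum_g\mu(g)k_{n-1}(g^{-1}w)\leq\left(\frac{n-1}{n}\right)^{D/2}e^{Dr^2/R^2}k_n(w).
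\end{equation}

Let $X_1,X_2,\dots$ be independent with law $\mu$, and put $W_n=X_n\cdots X_1$ and
\[
\nu_n(w):=\E\Big(1_{W_n=w}\prod_{j=2}^nq_j(W_j)\Big).
\]
Since $\nu_1\leq\Theta^{-1}k_1$, induction using \eqref{eq.step} gives $\nu_n\leq\Theta^{-1}n^{-D/2}e^{nDr^2/R^2}k_n$. With $N=\lfloor R^2/r^2\rfloor$ it follows that
\begin{equation}\label{eq.upper}
\sum_w\chi(w)\nu_N(w)\leq\Theta^{-1}N^{-D/2}e^{D}\Theta_{R^2/D}(f).
\end{equation}

It remains to bound the left side from below. Lemma \ref{lem.basic}(3) with $a=\log2$ gives $\E\rho(X_1)^2\leq2r^2$. The operator $P=\sum_g\mu(g)g$ is a self-adjoint contraction, and $1-x^n\leq n(1-x)$ on $[-1,1]$, so
\[
\E\rho(W_n)^2=2\langle(I-P^n)f,f\rangle\leq2nr^2.
\]
Consequently each of the following events has probability at most $1/4$.
\begin{enumerate}
\item $\sum_{n\leq N}\rho(W_n)/nR>12$. Indeed, this sum has mean at most $2\sqrt2$.
\item $\rho(W_N)>1/2$. Indeed, $\E\rho(W_N)^2\leq2R^2\leq1/18$.
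\item $\rho(W_n)>6nr$ for some $n$. This follows from the maximal ergodic inequality for the averages $n^{-1}\sum_{i\leq n}\rho(X_i)$, whose mean is at most $\sqrt2r$.
\end{enumerate}
By \eqref{eq.near}, the left side of \eqref{eq.upper} is therefore at least $e^{-12D}/8$. As $N\geq R^2/2r^2$, we get $\Psi(f,R)\geq\Psi(f,r)-13-\log8-\frac12\log2$, which suffices.
\end{proof}

\section{From one scale to every scale}\label{sec.scales}

We now show that a single volume comparison for a bump yields doubling at all small scales for a nearby vector.

\begin{proposition}\label{prop.scales}
Suppose that $f_0$ is a bump, $D\geq1$, $\epsilon\in(0,1]$ and
\[
|T|\leq(e^{25}\epsilon)^{-D}|B_{f_0}(\epsilon)|.
\]
Then there are $f\in\ell^2(G)$ and $\delta>0$ such that $B_f(\delta)$ is $36D$-dimensional and
\[
B_{f_0}(\epsilon)\subset B_f(\delta)\subset B_f(3\delta)\subset T.
\]
\end{proposition}
\begin{proof}
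We construct pairs $(f_k,r_k)$, starting from the given $f_0$, along which $\psi_k:=\Psi(f_k,r_k)$ increases. Each will satisfy
\begin{equation}\label{eq.record}
\Psi(f_k,r)\leq\psi_k\quad\text{for all }r\geq r_k.
\end{equation}
Let $r_0$ maximise $\Psi(f_0,\cdot)$ on $[\epsilon,\infty)$. Since $B_{f_0}(\epsilon)\subset T$ we have $\epsilon\leq e^{-25}$, and Lemma \ref{lem.basic}(2) gives $\psi_0\geq D^{-1}\log|T|+23$.

Given $(f_k,r_k)$, let $R_k$ be the least $R\geq r_k$ with $\Psi(f_k,R)=\psi_k-16$. As $\psi_k\geq\psi_0$ we have $R_k\leq e^{-7}$. Provided $\|f_k-f_0\|\leq1/4$, the last hypothesis of Proposition \ref{prop.growth} must fail for $(f_k,r_k,R_k)$. Let $(f_{k+1},r')$ witness this, and let $r_{k+1}$ maximise $\Psi(f_{k+1},\cdot)$ on $[r',\infty)$. Then \eqref{eq.record} holds for $k+1$, and
\begin{equation}\label{eq.move}
\begin{gathered}
r_{k+1}\geq r_k/2,\qquad\psi_{k+1}\geq\psi_k+r_k^2,\\
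\|f_{k+1}-f_k\|\leq\min\{6r_k,\,R_k(\psi_{k+1}-\psi_k)\}.
\end{gathered}
\end{equation}

We claim that if $k<n$, $r_k\leq2r$, and $R_i\leq r$ for all $k<i<n$, then
\begin{equation}\label{eq.drift}
\Delta:=\sum_{i=k}^{n-1}\|f_{i+1}-f_i\|\leq41r.
\end{equation}
Put $s=2r+2\Delta$. For $k<i<n$, Lemma \ref{lem.basic}(1) and \eqref{eq.record} give
\[
\psi_i-16+\log R_i=\phi(f_i,R_i)\leq\phi(f_k,s)+\tfrac12\leq\psi_k+\log s+\tfrac12.
\]
Hence $h(x):=\min\{r,se^{23-x}\}$ is at least $R_i$ on $[\psi_i-\psi_k,\psi_i-\psi_k+6]$. By \eqref{eq.move}, the term $\|f_{i+1}-f_i\|$ is at most the integral of $h$ over $[\psi_i-\psi_k,\psi_{i+1}-\psi_k]$. The term with $i=k$ is at most $12r$, so
\[
\Delta\leq12r+\int_0^\infty h=r\big(36+\log(2+2\Delta/r)\big).
\]
This implies \eqref{eq.drift}.

Taking $k=0$ and $r=e^{-7}$ shows that $\|f_n-f_0\|\leq1/4$ at every stage. The construction therefore continues indefinitely, and $f_n$ converges to some $f$. With $R^*:=\sup_kR_k\leq e^{-7}$ we have $\|f-f_0\|\leq41R^*$. Moreover $r_k\to0$: if $(\psi_k)$ is bounded then $\sum r_k^2<\infty$, and otherwise we use $r_k\leq|T|^{1/D}e^{-\psi_k}$.

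Now let $0<r<R^*$. There is a $k$ with
\[
r_k\leq2r,\qquad R_k\geq r,\qquad\|f-f_k\|\leq41r.
\]
If infinitely many $k$ have $R_k\geq r$, a large one of them will do. Otherwise take the last; then $r_k\leq2r_{k+1}<2r$, and \eqref{eq.drift} applies.

Put $r'=\max\{r,r_k\}$, which lies in $[r_k,R_k]$ and in $[r,2r]$. By \eqref{eq.record} and the definition of $R_k$,
\[
\phi(f_k,s)\leq\phi(f_k,r')+16+\log(s/r')\quad\text{for all }s\geq r'.
\]
Lemma \ref{lem.basic}(3) with $a=17$, and Lemma \ref{lem.basic}(2), now give
\begin{align*}
|B_f(108r)|&\geq|B_{f_k}(26r)|\geq\tfrac12e^{D\phi(f_k,r')},\\
|B_f(216r)|&\leq|B_{f_k}(298r)|\leq e^{D(\phi(f_k,r')+24)}.
\end{align*}
Thus $B_f(\delta)$ is $36D$-dimensional for $\delta:=100R^*$. It contains $B_{f_0}(\epsilon)$ since $\epsilon\leq R^*$, and $B_f(3\delta)\subset T$ by \eqref{eq.near}.
\end{proof}

\section{Almost invariant sets and Bohr sets}\label{sec.bohr}

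Polynomial growth supplies a bump by the usual pigeonhole argument.

\begin{lemma}\label{lem.folner}
Suppose that $A$ is a finite symmetric neighbourhood of the identity, $d\geq1$, $n\geq Cd^3$ and $|A^n|\leq n^d|A|$. For each integer $m$ with $d\log n\leq m<n$ there is an $l\in\{1,\dots,m\}$ such that
\[
|aA^l\triangle A^l|\leq4m^{-1}(d\log n)|A^l|\quad\text{for all }a\in A.
\]
In particular, there is a bump $f_0$ with $A\subset B_{f_0}(n^{-1/4})\subset T\subset A^n$.
\end{lemma}
\begin{proof}
Some $l\leq m$ has $|A^{l+1}|/|A^l|\leq n^{d/m}\leq1+2m^{-1}d\log n$, and both $aA^l$ and $A^l$ lie in $A^{l+1}$. For the last claim take $m=\lfloor n/2\rfloor$ and $f_0=|A^l|^{-1/2}1_{A^l}$.
\end{proof}

The moves of \S\ref{sec.scales} do not respect conjugation, so normal sets need a separate argument. We follow \cite{San} in using the Bohr set of a large spectrum. Defining it by the operator norm makes monomiality unnecessary. That one scale controls the dimension of an abelian Bohr set was noted in \cite{SanD}.

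\begin{proposition}\label{prop.normal}
Suppose that $A$, $d$ and $n$ are as in Lemma \ref{lem.folner} and $A$ is normal. Then there is an $O(d)$-dimensional ball $B$ in a bi-invariant pseudo-metric with $A\subset B\subset A^n$.
\end{proposition}
\begin{proof}
Put $k=\lceil d\log n\rceil+5$, and apply Lemma \ref{lem.folner} with $m=\lfloor n/2k\rfloor$. The uniform probability measure $\mu$ on $A^l$ then has $\|a\mu-\mu\|_1\leq\frac12n^{-1/4}$ for $a\in A$. The self-adjoint operator $P=\sum_g\mu(g)g$ commutes with $G$, so its spectral subspace $E$ for $\{x:|x|\geq1/2\}$ is $G$-invariant. Hence
\[
\rho(g):=\|(g-1)|_E\|_{\mathrm{op}}
\]
is a conjugation invariant length function. Write $B(r)$ for its balls. Each $v\in E$ is $Pv'$ with $\|v'\|\leq2\|v\|$, so $A\subset B(n^{-1/4})$.

The vector $u=P^{k-1}\mu$ is a probability measure on $A^{kl}$, so $\|u\|^2\geq n^{-d}|A|^{-1}$. Its component in $E^\perp$ has squared norm at most $4^{1-k}|A|^{-1}\leq\|u\|^2/256$. If $\rho(g)\leq1$ it follows that $\|gu-u\|<\sqrt2\|u\|$, so the supports of $u$ and $gu$ meet. Thus $B(1)\subset A^{2kl}\subset A^n$.

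By the pigeonhole principle there is therefore a $\delta\in[8n^{-1/4},1/4]$ with $|B(4\delta)|\leq e^{O(d)}|B(\delta/8)|$. Let $0<r\leq\delta$ and $q=\lfloor\delta/r\rfloor$. If $U$ and $V$ are the operators on $E$ given by two elements of $B(2r)$, then
\[
U^q-V^q=\sum_{i=0}^{q-1}U^i(U-V)V^{q-1-i}.
\]
Each summand is within $2rq\|U-V\|\leq\frac12\|U-V\|$ of $U-V$, so $\|U^q-V^q\|\geq\frac q2\|U-V\|$.

Take a maximal subset of $B(2r)$ whose points are more than $r$ apart. Their $q$th powers lie in $B(2\delta)$ and are more than $\delta/4$ apart, so there are at most $|B(4\delta)|/|B(\delta/8)|$ of them. Hence $|B(2r)|\leq e^{O(d)}|B(r)|$, and we take $B=B(\delta)$.
\end{proof}

\section{Flat orbits}\label{sec.flat}

This section and the next are needed only for Theorem \ref{thm.nil}. Here we find a vector whose orbit is locally close to a low-dimensional affine subspace. This parallels the extraction of finite-dimensional representations from harmonic functions by Kleiner \cite{Kle} and Ozawa \cite{Oza}. Maximising with a penalty term follows \cite{GGMT,Rag}.

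\begin{proposition}\label{prop.flat}
Suppose that $f_0$ is a bump, $D\geq1$, $m\geq CD^6$, $J=m^4$ and $|T|\leq e^{DJ}\Theta_{e^{-J}}(f_0)$. Then there are a length function $N$, with balls $U(s):=B(N,s)$, and a positive $\eta=O(D^{3/2}m^{-1/4})$ such that
\begin{enumerate}
\item $U(1)\subset T$, $|U(1)|\leq m^{O(D^2)}|U(\eta)|$ and $|T|\leq e^{O(DJ)}|U(\eta)|$;
\item $N(h^{-1}gh)\leq3N(g)+\eta$ for all $g,h\in U(1)$;
\item $N(g^2)\geq\frac32N(g)$ whenever $2\eta\leq N(g)\leq1/4$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{An extremal vector.} Put $\kappa=4D/J$ and $\beta=16DJ$, and choose $(f,s)\in\ell^2(G)\times\mathbb{R}$ to maximise
\[
\log\Theta_{e^{-s}}(f)-\kappa(s-J)^2-\beta\|f-f_0\|^2.
\]
A maximiser exists because this function is weakly upper semicontinuous and has bounded superlevel sets. Write $t=e^{-s}$, $\rho=\rho_f$ and $b(g)=gf-f$. Comparison with $(f_0,J)$ gives
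\[
|s-J|\leq J/2,\qquad\|f-f_0\|\leq1/4,\qquad\Theta_t(f)\geq e^{-DJ}|T|.
\]

Let $g$ have law $\mu_{f,t}$, and put $x=b(g)/\sqrt t$, $\Sigma=\E\,x\otimes x$ and $\tau=\E\|x\|^2$. Differentiating in $s$ gives $\tau=4\kappa(J-s)\leq8D$. Maximality in $s$ then gives, for all real $\lambda$,
\begin{equation}\label{eq.tangent}
\log\Theta_{e^\lambda t}(f)\leq\log\Theta_t(f)+\tau\lambda/2+\kappa\lambda^2.
\end{equation}
Maximality in $f$, together with Lemma \ref{lem.cs} applied to $\Theta_t(f,f+\sqrt t\zeta)$, gives for all $\zeta\in\ell^2(G)$
\[
\log\E e^{\langle x,\zeta\rangle}\leq\beta\sqrt t\langle f-f_0,\zeta\rangle+\tfrac12(1+\beta t)\|\zeta\|^2.
\]
Expanding to second order at $\zeta=0$ and using $t\leq e^{-J/2}$, we get
\begin{equation}\label{eq.cov}
\|\E x\|\leq e^{-J/5},\qquad\Sigma\leq(1+e^{-J/5})I.
\end{equation}

\emph{A larger scale.} For $0\leq\lambda\leq m^2$ let $Z(\lambda)=\sum_{w\in T}\exp(-\rho(w)^2/2e^\lambda t)$. As $e^\lambda t\leq e^{-J/4}$, the terms with $\rho(w)>1/2$ sum to at most $\Theta_t(f)$. So \eqref{eq.near} gives
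\[
\Theta_t(f)\leq Z(\lambda)\leq3\Theta_{e^\lambda t}(f).
\]
By \eqref{eq.tangent} and the mean value theorem there is a $\lambda\in[m,m^2]$ with $2(\log Z)'(\lambda)\leq\tau+O(D/m)$.

Put $t'=e^\lambda t$. Let $w\in T$ be independent of $g$, with the symmetric law $\nu(w)=Z(\lambda)^{-1}\exp(-\rho(w)^2/2t')$, and put $y=b(w)/\sqrt{t'}$. The choice of $\lambda$ says that
\begin{equation}\label{eq.y}
\E\|y\|^2\leq\tau+O(D/m).
\end{equation}
Each of $\|x\|$ and $\|y\|$ exceeds $u$ with probability at most $e^{DJ-u^2/2}$. In particular their moments of any fixed order are $m^{O(1)}$.

\emph{Summation by parts.} Put $z=wx$ and $\theta=e^{-\lambda/2}$, so that $b(wg)/\sqrt{t'}=y+\theta z$. For an orthogonal projection $Q$ let
\[
\Delta_Q:=\tfrac12\big(\|Q(y+\theta z)\|^2-\|Qy\|^2\big)=\theta\langle Qy,z\rangle+\tfrac12\theta^2\|Qz\|^2.
\]
On the event $wg\in T$, the involution $(w,g)\mapsto(wg,g^{-1})$ negates $\Delta_Q$. It also preserves
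\[
\mu_{f,t}(g)\nu(w)\big(1-\tanh(\Delta_I/2)\big)=\mu_{f,t}(g)\frac{2\nu(w)\nu(wg)}{\nu(w)+\nu(wg)}.
\]
Therefore $\E1_{wg\in T}(1-\tanh(\Delta_I/2))\Delta_Q=0$.

If $wg\notin T$ then $\rho(w)>1/4$ or $\rho(g)>1/4$. This has probability at most $2\exp(DJ-e^{J/4}/32)$, so dropping the indicator costs $O(\theta^3)$. By \eqref{eq.cov} we also have $\theta\,\E\langle Qy,z\rangle=O(\theta^3)$. Using $\tanh u=u+O(u^2)$ and dividing by $\theta^2/2$, we obtain
\begin{equation}\label{eq.stein}
\E\|Qz\|^2=\E\langle y,z\rangle\langle Qy,z\rangle+O(1/m),
\end{equation}
because $\theta m^{O(1)}=O(1/m)$.

First take $Q=I$. Since $w^{-1}b(w)=-b(w^{-1})$ and $\nu$ is symmetric, \eqref{eq.stein} becomes $\tau=\E\langle\Sigma y,y\rangle+O(1/m)$. Let $V$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue at least $1/2$, so $\dim V\leq16D$. From now on let $Q$ be the projection onto $V^\perp$. By \eqref{eq.cov},
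\[
\langle\Sigma y,y\rangle\leq(1+e^{-J/5})\|y\|^2-\tfrac12\|Qy\|^2,
\]
and so \eqref{eq.y} gives $\E\|Qy\|^2=O(D/m)$. Now apply \eqref{eq.stein} with this $Q$, averaging over $x$ first:
\[
\tfrac12\E\|Qw|_V\|_{\mathrm{op}}^2\leq\E\|Qz\|^2\leq2\E\|y\|\|Qy\|+O(1/m)=O(Dm^{-1/2}).
\]

\emph{The length function.} By Markov's inequality there are a symmetric set $W\subset T$ containing $1_G$, with $\nu(W)\geq9/10$, and a number $\sigma=O(D^{1/2}m^{-1/4})$, such that every $w\in W$ has
\[
\rho(w)=O(\sqrt{Dt'}),\qquad\|Qb(w)\|\leq\sigma\sqrt{t'},\qquad\|Qw|_V\|_{\mathrm{op}}\leq\sigma.
\]
Put $r=c\sqrt{t'/D}$. If $h\in B_f(r)$ and $w\in W$ then $hw\in T$ and $\nu(hw)\geq\nu(w)/2$. Hence $hW$ meets $W$, and so $B_f(r)\subset W^2$.

For $v\in V$ with $\|v\|\leq r$ write $\delta_h(v)=(h-1)(f+v)$, and define the length function
\[
N(h):=r^{-1}\sup_v\|\delta_h(v)\|.
\]
Then $U(1)\subset B_f(r)\subset T\cap W^2$, and $N(h^{-1}h')=r^{-1}\sup_v\|\delta_h(v)-\delta_{h'}(v)\|$. For $h=w_1w_2\in W^2$ we have $\delta_h(v)=b(w_1)+w_1(b(w_2)+w_2v)-v$. It follows that, with $\eta=CD^{3/2}m^{-1/4}$,
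\[
\|\delta_h(v)\|=O(Dr),\qquad\|Q\delta_h(v)\|\leq\eta r/4\qquad(h\in W^2).
\]

The maps $(I-Q)\delta_h$ with $h\in W^2$ thus lie in a ball of radius $O(Dr)$ in a normed space of affine maps of dimension $O(D^2)$. Cover this ball by $m^{O(D^2)}$ sets of diameter at most $\eta r/2$. If $h$ and $h'$ fall in the same set then $N(h^{-1}h')\leq\eta$. So $|W^2|\leq m^{O(D^2)}|U(\eta)|$. Since $|W|\geq\frac9{10}Z(\lambda)\geq\frac9{10}e^{-DJ}|T|$, this proves (1).

Finally, $\|(h-1)v\|\leq N(h)\|v\|$ on $V$, since $2(h-1)v=\delta_h(v)-\delta_h(-v)$. Splitting $\delta_g(v)$ along $V\oplus V^\perp$, we get
\[
\|(h-1)\delta_g(v)\|\leq(N(g)N(h)+\eta/2)r\quad\text{for }g,h\in U(1).
\]
The identity $\delta_{gh}-\delta_{hg}=(g-1)\delta_h-(h-1)\delta_g$ now gives $N(g^{-1}h^{-1}gh)\leq2N(g)N(h)+\eta$, which implies (2). The identity $\delta_{g^2}=2\delta_g+(g-1)\delta_g$ gives $N(g^2)\geq2N(g)-N(g)^2-\eta/2$, which implies (3).
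\end{proof}

\section{Commutators and nilpotence}\label{sec.comm}

The length function just found carries no useful information below the scale $\eta$. We repair this with the escape norm and convolution argument of Gleason \cite{Gle}, following \cite[\S8]{BGT}. Working in $\ell^1$ with exponential weights makes the losses logarithmic in the doubling constant.

\begin{proposition}\label{prop.nil}
Suppose that $\Lambda\geq1$ and $0<\eta\leq c\Lambda^{-17}$. Suppose that $N$ is a length function satisfying (2) and (3) of Proposition \ref{prop.flat}, with $U(1)$ finite and $|U(1)|\leq e^\Lambda|U(\eta)|$. Then there are subgroups $H\lhd\Gamma\leq G$ with $H\subset U(1)$ and $U(\eta)\subset\Gamma$, such that $\Gamma/H$ is nilpotent of class $O(\Lambda)$.
\end{proposition}

We assume these hypotheses throughout the section. We may also assume $G\neq U(1/64)$, since otherwise $H=\Gamma=G$ works. Products of functions are taken in the group algebra.

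Put $\esc(g)=1/n$ if $n$ is the least positive integer with $g^n\notin U(1/4)$, and $\esc(g)=0$ if there is no such $n$. Then $\esc(g^{-1})=\esc(g)\leq4N(g)$.

\begin{lemma}\label{lem.esc}
The following hold.
\begin{enumerate}
\item If $2\eta\leq\epsilon\leq1/4$, $i\geq0$ and $i\esc(g)<\epsilon^2$, then $N(g^i)\leq\epsilon$.
\item If $h\in U(1)$ then $\esc(h^{-1}gh)\leq256\esc(g)$.
\item If $\omega$ is a probability measure on $U(1/8)$ then $\|(g-1)\omega\|_1\geq2\esc(g)$.
\item If $\rho$ is a length function with $\rho\geq\delta>0$ outside $U(1/64)$, then there is a probability measure $\psi$ on $U(1/32)$ with $\|(g-1)\psi\|_1\leq8\Lambda\rho(g)/\delta$ for all $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $j=\lfloor2\log_2\epsilon^{-1}\rfloor$, so that $g^i,g^{2i},g^{4i},\dots,g^{2^ji}\in U(1/4)$. If $N(g^i)>\epsilon$ then $N(g^{2^ji})\geq(3/2)^j\epsilon>1/4$, a contradiction.

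For (2), if $N(h^{-1}g^nh)>1/4$ then $N(g^n)>1/16$, and so $n\esc(g)\geq1/256$ by (1). For (3), if $g^n\notin U(1/4)$ then $2=\|(g^n-1)\omega\|_1\leq n\|(g-1)\omega\|_1$.

For (4), put $u(x)=\delta^{-1}\min\{\rho(xy^{-1}):y\in U(1/64)\}$ and
\[
F:=\max\{e^{(\Lambda+1)(1-u)}-1,0\}.
\]
Then $F$ is supported in $U(1/32)$, and $\|F\|_1\geq e^\Lambda|U(1/64)|\geq|U(1)|$. Also
\[
|F(gx)-F(x)|\leq2\Lambda\delta^{-1}\rho(g)\big(1+\max\{F(gx),F(x)\}\big),
\]
and the left side vanishes unless $x$ or $gx$ lies in $U(1)$. Sum over $x$ and take $\psi=F/\|F\|_1$.
\end{proof}

\begin{lemma}\label{lem.gleason}
There are a probability measure $\omega$ and a number $1\leq L=O(\Lambda^{10})$ with the following properties. Writing $\partial_g:=(g-1)\omega$ and $|g|:=\|\partial_g\|_1$, we have $2\esc(g)\leq|g|=O(\Lambda^5\esc(g))$, and
\begin{equation}\label{eq.linear}
\|\partial_{gh}-\partial_g-\partial_h\|_1\leq L|g||h|\quad\text{whenever }|h|<2.
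\end{equation}
\end{lemma}
\begin{proof}
If $a$ is supported in $U(1)$ and $\psi$ is finitely supported, then the identity $(g-1)x=x(x^{-1}gx-1)$ gives
\begin{equation}\label{eq.conv}
\|(g-1)a\psi\|_1\leq\|a\|_1\max_{x\in U(1)}\|(x^{-1}gx-1)\psi\|_1.
\end{equation}

For $\alpha\geq0$ put $\esc_\alpha=\max\{\esc,\alpha\}$. Let $\rho_\alpha(g)$ be the infimum of $\sum_i\esc_\alpha(g_i)$ over all factorisations $g=g_1\cdots g_k$ with $k\geq0$. This is a length function. Let $\delta_\alpha$ be its infimum outside $U(1/64)$. We shall show that $\delta_0\geq c\Lambda^{-4}$.

Fix $\alpha>0$, so that $\delta_\alpha\geq\alpha$. Let $\varphi$ and $\psi$ be the measures given by Lemma \ref{lem.esc}(4) for $N$ and $\rho_\alpha$ respectively. Given $\epsilon\in[2\eta,1/4]$ and $g\in G$, put $n=\lceil\epsilon^2/\esc_\alpha(g)\rceil$. Then $N(g^i)\leq\epsilon$ for $0\leq i<n$. Now
\[
n(g-1)=(g^n-1)-\sum_{i=0}^{n-1}(g-1)(g^i-1).
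\]
Applying \eqref{eq.conv} with $a=(g^i-1)\varphi$, and Lemma \ref{lem.esc}(2), we get
\[
\|(g-1)\varphi\psi\|_1\leq\big(2\epsilon^{-2}+O(\Lambda^2\epsilon/\delta_\alpha)\big)\esc_\alpha(g).
\]
The left side is a length function of $g$, so we may replace $\esc_\alpha$ by $\rho_\alpha$ on the right. Outside $U(1/64)$ the left side is at least $2^{-11}$, by Lemma \ref{lem.esc}(1) and (3). Taking the infimum gives
\[
2^{-11}\leq2\epsilon^{-2}\delta_\alpha+O(\Lambda^2\epsilon).
\]
With $\epsilon$ a small constant multiple of $\Lambda^{-2}$ we get $\delta_\alpha\geq c\Lambda^{-4}$. Letting $\alpha\to0$ in each fixed factorisation gives $\delta_0\geq c\Lambda^{-4}$.

Lemma \ref{lem.esc}(4) for $\rho_0$ now gives a measure $\psi$ with $\|(g-1)\psi\|_1=O(\Lambda^5\esc(g))$. Put $\omega=\psi^2$. The bounds on $|g|$ follow, using Lemma \ref{lem.esc}(3). If $|h|<2$ then $h\in U(1/4)$, and \eqref{eq.linear} follows from \eqref{eq.conv} with $a=(h-1)\psi$ and Lemma \ref{lem.esc}(2).
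\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.nil}]
Put $q=\lceil2\Lambda\rceil$ and $s=1/(100Lq^2)$. For $j\geq0$ let $\Gamma_j$ be generated by the elements with $|g|\leq2^{-j}s/100$. Put $\Gamma=\Gamma_0$ and $H=\{g:|g|=0\}$. On $U(\eta)$ we have $|g|=O(\Lambda^5\eta)\leq s/100$, so $U(\eta)\subset\Gamma$. The set $\{g:|g|<2\}$ lies in the finite set $U(1/4)$, so $H\subset U(1)$ and $\Gamma_j=H$ for large $j$.

If $g$ is one of the given generators of $\Gamma_j$, and $h$ one of those of $\Gamma$, then
\[
|g^{-1}h^{-1}gh|=\|\partial_{gh}-\partial_{hg}\|_1\leq2L|g||h|\leq|g|/2.
\]
Hence, as in Zassenhaus's classical argument, each $\Gamma_j$ is normal in $\Gamma$ and $[\Gamma_j,\Gamma]\subset\Gamma_{j+1}$. It suffices to show that $\Gamma_j\neq\Gamma_{j+1}$ for fewer than $5q$ indices $j$.

Suppose not, and choose such indices $j_1>\dots>j_q$ with gaps at least $5$. Let $u_i$ be a generator of $\Gamma_{j_i}$ outside $\Gamma_{j_i+1}$, and put $l_i=|u_i|$ and $v_i=\partial_{u_i}/l_i$. Then $\sum_{k<i}l_k\leq l_i/8$. Also $|\gamma u_i|>l_i/2$ for all $\gamma\in\Gamma_{j_i+1}$, because $\gamma u_i\notin\Gamma_{j_i+1}$. Repeated use of \eqref{eq.linear} gives, for any integers $n_k$,
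\begin{equation}\label{eq.words}
\Big\|\partial_{u_1^{n_1}\cdots u_q^{n_q}}-\sum_kn_k\partial_{u_k}\Big\|_1\leq2L\Big(\sum_k|n_k|l_k\Big)^2.
\end{equation}

Given $a_1,\dots,a_{i-1}\in\{-1,0,1\}$, take $n_k=a_k\lfloor l_i/l_k\rfloor$ for $k<i$, $n_i=1$, and $n_k=0$ for $k>i$. This gives
\[
l_i\Big\|v_i+\sum_{k<i}a_kv_k\Big\|_1\geq\frac{l_i}2-\frac{l_i}8-2Lq^2l_i^2\geq\frac{l_i}4.
\]
So the vectors $\sum_ia_iv_i$ with $a\in\{0,1\}^q$ are at least $1/4$ apart.

For such $a$ put $g_a=\prod_iu_i^{a_i\lfloor s/l_i\rfloor}$. By \eqref{eq.words}, $\partial_{g_a}$ is within $s/25$ of $s\sum_ia_iv_i$. Hence $|g_a^{-1}g_{a'}|\geq s/8$ for $a\neq a'$, and the $2^q$ sets $g_aU(\eta)$ are disjoint. They lie in $\{g:|g|<2\}\subset U(1)$. Thus $2^q\leq e^\Lambda$, a contradiction.
\end{proof}

\section{The proofs of the main theorems}\label{sec.proofs}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm.main}]
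Take the bump from Lemma \ref{lem.folner} and put $\epsilon=n^{-1/4}$. Since $n$ is large, $e^{25}\epsilon\leq n^{-1/8}$, and so
\[
|T|\leq n^d|A|\leq(e^{25}\epsilon)^{-8d}|B_{f_0}(\epsilon)|.
\]
Proposition \ref{prop.scales} with $D=8d$ gives the required ball. The normal case is Proposition \ref{prop.normal}. For the last assertion take $n=\lceil Cd^3\rceil$.
\end{proof}

Under the hypothesis $|A^3|\leq K|A|$, Ruzsa's triangle inequality gives $|A||A^{k+1}|\leq|A^k||A^3|$. Hence $|A^k|\leq K^{k-2}|A|$ for $k\geq3$.

\begin{proof}[Proof of Theorem \ref{thm.trip}]
Apply Lemma \ref{lem.ap} and then Proposition \ref{prop.scales}, both with $\epsilon=e^{-26}$. For some $1\leq d=O(\log^2K\log\log K)$ we get a $d$-dimensional ball $B_f(\delta)$ with
\begin{equation}\label{eq.inner}
B_f(3\delta)\subset A^8,\qquad|B_f(\delta)|\geq e^{-d}|A|.
\end{equation}
Give $g$ the cost $\rho_f(g)$ if this is less than $\delta$. Otherwise give it the cost $\delta$ if $g\in A$, and $3\delta$ if not. Let $\rho(g)$ be the infimum of the total costs of factorisations of $g$.

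Then $\rho$ is a length function, $A\subset B(\rho,\delta)$, and $B(\rho,r)=B_f(r)$ for $r<\delta$. A factorisation of cost less than $3\delta$ has at most two factors of cost $\delta$, so $B(\rho,2\delta)\subset A^{26}$. Thus $|B(\rho,2\delta)|\leq K^{24}(2e)^d|B(\rho,\delta/2)|$, and $B(\rho,\delta)$ is $O(d+\log K)$-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nil}]
Take $d$ and $B_f(\delta)$ as in \eqref{eq.inner}. Put $D=6d$, $m=(CD)^{150}$, $J=m^4$, $n=\lceil e^{2J}\rceil$ and $S=B_f(\delta/n)$. Then
\[
S^n\subset B_f(\delta)\subset A^8,\qquad|B_f(\delta)|\leq n^{2d}|S|.
\]
Lemma \ref{lem.folner} applied to $S$ gives a bump $f_0$ with $S\subset B_{f_0}(e^{-J/2})\subset T\subset S^n$. Hence $\Theta_{e^{-J}}(f_0)\geq|S|/4\geq e^{-DJ}|T|$, and Proposition \ref{prop.flat} applies.

Its conclusions give the hypotheses of Proposition \ref{prop.nil} with $\Lambda=O(D^2\log m)$, because
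\[
\eta\Lambda^{17}=O(D^{71/2}m^{-1/4}\log^{17}m)
\]
is as small as we please when $C$ is large. We obtain $H\lhd\Gamma$ with $H\subset A^8$ and $\Gamma/H$ nilpotent of class $O(D^2\log D)=O(\log^5K)$. Moreover
\[
|\Gamma\cap A^8|\geq|U(\eta)|\geq e^{-O(DJ)}|S|\geq e^{-O(DJ)}|A|.
\]
Elements of $A$ in distinct left cosets of $\Gamma$ give disjoint translates of $\Gamma\cap A^8$ inside $A^9$. So $A$ meets at most $K^7e^{O(DJ)}=\exp(O(D^{601}))$ cosets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.gromov}]
By the pigeonhole principle there is an $l\in[\sqrt n,n/3]$ with $|S^{3l}|\leq\exp(O((\log n)^c))|S^l|$. For $c$ small and $n$ large, Theorem \ref{thm.nil} shows that $S^l$ meets fewer than $l$ left cosets of some $\Gamma$ with a finite normal subgroup $H$ and $\Gamma/H$ nilpotent. Then $S^{j+1}\Gamma=S^j\Gamma$ for some $j<l$, so $G=S^j\Gamma$ and $\Gamma$ has finite index. The centraliser of $H$ in $\Gamma$ is nilpotent and has finite index.
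\end{proof}

\appendix
\section{From small tripling to an almost invariant bump}

The lemma below adapts the sampling method of Croot and Sisask \cite{CS}. Exponentiating the samples and estimating them by Hoeffding's lemma is as in Hosseini, Kelley and Lovett \cite{HKL}. They, and also Polcyn, Reiher and Schoen \cite{PRS}, obtain quadratic bounds for Bogolyubov's lemma in $\mathbb{F}_2^n$. To work in a general group we sample from a measure which reproduces itself.

\begin{lemma}\label{lem.ap}
Suppose that $A$ and $K$ are as in Theorem \ref{thm.trip} and $\epsilon\in(0,1]$. Then there is a bump $f_0$ with $T\subset A^8$ and
\[
|B_{f_0}(\epsilon)|\geq\exp(-O_\epsilon(\log^2K\log\log K))|A|.
\]
\end{lemma}
\begin{proof}
For an integer $k$ put $M=k|A^5|$ and $\lambda=4\log(1+M/|A|)+2=O(\log kK)$. Choose $k=O_\epsilon(\log^2K)$ so that $k\geq8\lambda^2/\epsilon^2$. Write $\Phi(u)=\int_0^u\log(1+Mv)\,dv$. Let $\mu$ maximise
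\[
\mathcal E(\mu):=\frac\lambda2\sum_x\mu(x)F(x)-\sum_x\Phi(\mu(x)),\qquad F(x):=\mu(xA^2),
\]
among probability measures on $A^6$. There is then a Lagrange multiplier $\gamma$ with
\begin{equation}\label{eq.kkt}
\log(1+M\mu(x))=\max\{\lambda F(x)-\gamma,0\}\quad\text{for }x\in A^6.
\end{equation}
Average this against $\mu$, use $u\log(1+Mu)\leq\Phi(u)+u$, and compare $\mu$ with the uniform measure on $A$. This gives
\[
\gamma\geq2\mathcal E(\mu)-1\geq\lambda-2\log(1+M/|A|)-1=\lambda/2.
\]
So $F>1/2$ on $\supp\mu$, and any $x,x'\in\supp\mu$ have $x^{-1}x'\in A^4$. As $\mathcal E$ is invariant under left translation, we may assume that $\supp\mu\subset A^4$. Then $F$ vanishes outside $A^6$, and \eqref{eq.kkt} gives
\begin{equation}\label{eq.sandwich}
M\mu\leq e^{\lambda F-\gamma}\leq1+M\mu\quad\text{on }G.
\end{equation}
Put $f_0=\sqrt\mu$, so that $T\subset A^8$.

Let $X$ be uniform on $A$. Given $X$, let $Z_1,\dots,Z_k\in A^5$ be independent with law $X\mu$. Let $F_j(x)$ be the proportion of $Z_1,\dots,Z_j$ lying in $xA^2$; its conditional mean is $F(X^{-1}x)$. Put
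\[
\sigma_j=M^{-1}\sum_{x\in A^5}e^{\lambda F_j(x)-\gamma},\qquad Q_j=(M\sigma_j)^{-1}e^{\lambda F_j-\gamma}1_{A^5},
\]
so that $Q_j$ is a probability measure. By Hoeffding's lemma and the upper bound in \eqref{eq.sandwich}, $\E\sigma_j\leq e^{\lambda^2/8j}(1+1/k)$. The lower bound in \eqref{eq.sandwich} then controls the Kullback--Leibler divergence:
\[
\E\KL(X\mu\,\|\,Q_j)\leq\E\log\sigma_j\leq\lambda^2/j.
\]

Since $Q_j$ depends only on $Z_1,\dots,Z_j$, this also bounds the conditional mutual information $I(X;Z_{j+1}\mid Z_1,\dots,Z_j)$. Moreover $I(X;Z_1)\leq\lambda$, because $\mu\leq e^\lambda/|A^5|$. The chain rule gives
\[
I(X;Z_1,\dots,Z_k)=O(\lambda^2\log k).
\]
The divergence dominates the squared distance between square roots, so $\E\|Xf_0-\sqrt{Q_k}\|^2\leq\epsilon^2/8$. With probability at least $1/2$, then, $X$ lies in the set $\{x:\|xf_0-\sqrt{Q_k}\|\leq\epsilon/2\}$. This set is determined by $Z_1,\dots,Z_k$ and has at most $|B_{f_0}(\epsilon)|$ elements. By Fano's inequality,
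\[
\tfrac12\log\big(|A|/|B_{f_0}(\epsilon)|\big)\leq I(X;Z_1,\dots,Z_k)+\log2,
\]
and the lemma follows.
\end{proof}

\end{document}
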